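\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}

\begin{document}

\title{Critical Sets on Convex and Quasiconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a non-trivial harmonic function which vanishes on an open piece of the boundary of $\Omega\subset\RR^n$. We estimate the set formed by the interior critical points of $u$ and the boundary points at which $u$ changes sign. If $\Omega$ is convex, this set is $(n-2)$-rectifiable, and its $(n-2)$-dimensional upper Minkowski content is bounded, up to the boundary, in terms of the frequency alone. If $\Omega$ is only quasiconvex, for instance $C^1$, its upper Minkowski dimension is at most $n-2$. These results answer questions of McCurdy and of Gallegos. For functions which vanish to finite order, we show that the exact threshold for finite content is a square Dini condition on the modulus of quasiconvexity.
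\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The critical set of a non-constant harmonic function has locally finite $(n-2)$-dimensional Minkowski content. This paper determines how much of that statement survives up to a rough boundary on which the function vanishes.

Let $\Omega\subset\RR^n$, $n\ge2$, be a connected open set, let $V\subset\partial\Omega$ be relatively open, and let $u\in C(\Omega\cup V)$ be harmonic in $\Omega$, with $u=0$ on $V$ and $u\not\equiv0$. We extend $u$ by zero and put
\[
\Sg(u)=V\cap\overline{\{y\in\Omega:u(y)=0\}},\qquad \CC(u)=\{y\in\Omega:\nabla u(y)=0\}\cup\Sg(u).
\]
We call $\CC(u)$ the \emph{critical set}. Its boundary part $\Sg(u)$ was studied by Gallegos \cite{G}, who showed that it equals $\{x\in V:\nabla u(x)=0\}$ on $C^{1,\mathrm{Dini}}$ domains. On rougher domains the geometry alone can force $\nabla u$ to vanish on a dense subset of $V$ (Remark \ref{r:classical}), and $\Sg(u)$ is the appropriate substitute.

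\subsection{Background on Critical Sets at the Boundary}
Lin \cite{Lin} asked whether $\{x\in V:\nabla u(x)=0\}$ has zero surface measure on every Lipschitz domain, and proved that it has dimension at most $n-2$ on $C^{1,1}$ domains. The question has a positive answer on convex domains \cite{AEK}, $C^{1,\mathrm{Dini}}$ domains \cite{AE,KN}, domains with small Lipschitz constant \cite{T}, and quasiconvex domains \cite{Cai}.

In the interior, Cheeger, Naber and Valtorta \cite{CNV} bounded the volume of the $r$-neighborhood of the critical set by $C_\epsilon r^{2-\epsilon}$, and Naber and Valtorta \cite{NV1} removed the $\epsilon$. On $C^{1,\mathrm{Dini}}$ domains, Kenig and Zhao \cite{KZ1} obtained the bound $Cr^2$ for $\{u=0=|\nabla u|\}$. They proved that the full critical set has locally finite $\HH^{n-2}$ measure on $C^{1,\alpha}$ domains \cite{KZ3}, and Jiang and Wang \cite{JW} recently extended this to $C^{1,\mathrm{Dini}}$ domains.

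Less is known without a Dini continuous normal. For convex domains, McCurdy \cite{M} proved the bound $C_\epsilon r^{2-\epsilon}$ for the interior critical points together with the generalized critical points on the boundary, meaning the points at which $\partial\Omega$ has a tangent plane and the blow-ups of $u$ are not linear. He left open whether the $(n-2)$-dimensional Minkowski content is finite. His set is contained in $\CC(u)$, because a homogeneous harmonic function of one sign which vanishes on the boundary of a half-space is linear. Our first theorem therefore settles his question.

\begin{thm}\label{t:convex}
Let $\Omega$ be convex with $0\in\partial\Omega$. Let $0\not\equiv u\in C(\overline{B_2})$ be harmonic in $\Omega\cap B_2$ and zero on $B_2\setminus\Omega$, and suppose that $2\int_{B_2}|\nabla u|^2\le\Lambda\int_{\partial B_2}u^2$. Then $\CC(u)\cap B_{1/4}$ is $(n-2)$-rectifiable, and
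\[
\Vol\big(B_r(\CC(u)\cap B_{1/4})\big)\le C(n,\Lambda)\,r^2\qquad\text{for all }0<r\le1.
\]
\end{thm}

Here $B_r(E)$ is the open $r$-neighborhood of $E$. To go beyond convexity, let $\omega\ge0$ be non-decreasing with $\omega(0^+)=0$. A function $\varphi$ is \emph{$\omega$-convex} if
\begin{equation}\label{e:semi}
\varphi(ta+(1-t)b)\le t\varphi(a)+(1-t)\varphi(b)+t(1-t)|a-b|\,\omega(|a-b|),\qquad 0\le t\le1.
\end{equation}
We say that $\Omega$ is \emph{$\omega$-convex along $V$} if, near each point of $V$ and after a rigid motion, it is the region above the graph of a Lipschitz function which is $C\omega$-convex for some $C$. Convex domains correspond to $\omega=0$, and $C^{1,\omega}$ domains are $\omega$-convex. Every $C^1$ domain, and every quasiconvex Lipschitz domain in the sense of \cite{ZZ,Cai}, is $\omega$-convex for some $\omega$. For these two classes, the best previous bound on the dimension of $\Sg(u)$ was $n-1-\epsilon$ \cite{G,Cai}.

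We say that $u$ \emph{vanishes to finite order} at $x$ if $\limsup_{r\to0}r^{-m}\int_{B_r(x)}u^2>0$ for some $m$.

\begin{thm}\label{t:general}
Let $\Omega$ be $\omega$-convex along $V$, and let $K\subset V$ be compact. Then $K$ has a neighborhood $U$ with the following properties.
\begin{enumerate}
\item[(a)] $\overline{\dim}_{\mathcal M}(\CC(u)\cap U)\le n-2$.
\item[(b)] If $u$ vanishes to finite order at each point of $K$, then for some $C<\infty$,
\[
\Vol\big(B_r(\CC(u)\cap U)\big)\le Cr^2\exp\Big(C\int_r^1\omega(t)^2\frac{dt}t\Big),\qquad0<r\le1.
\]
If also $\int_0^1\omega^2\,dt/t<\infty$, then $\CC(u)\cap U$ is $(n-2)$-rectifiable.
\item[(c)] If $\int_0^1\omega\,dt/t<\infty$, then $u$ vanishes to finite order at every point of $V$.
\end{enumerate}
\end{thm}

The estimate in (b) is optimal, apart from the values of the constants.

\begin{thm}\label{t:sharp}
Let $n\ge3$, and let $\omega:(0,\infty)\to(0,1]$ be non-decreasing with $\omega(t)/t$ non-increasing. There are $\Omega$, $V$, a function $u$ vanishing to finite order at every point of $V$, and a compact set $K\subset\Sg(u)$, such that for some $c>0$,
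\[
\Vol(B_r(K))\ge c\,r^2\exp\Big(c\int_r^1\omega(t)^2\frac{dt}t\Big),\qquad0<r\le1.
\]
The set $V$ is a graph with Lipschitz constant as small as we please, and it is $C^{1,\omega}$ if $\omega(0^+)=0$. If $\int_0^1\omega^2\,dt/t=\infty$, then $\HH^{n-2}(K)=\infty$.
\end{thm}

Gallegos \cite{G} asked whether $\Sg(u)$ locally has upper Minkowski dimension at most $n-2$ on $C^1$ domains, and on domains with small Lipschitz constant. Theorem \ref{t:general}(a) gives a positive answer to the first question. Theorem \ref{t:sharp} with $\omega\equiv1$ gives a negative answer to the second. The examples of Kenig and Zhao \cite{KZ2} show that the Dini condition cannot be dropped if one counts every boundary point where the gradient vanishes. For $\CC(u)$, the threshold is instead the square Dini condition.

Two things are not proved here. First, $C(n,\Lambda)$ comes from compactness, so we obtain no boundary analog of the quadratic dependence on the frequency now known for the Hausdorff measure in the interior \cite{FGJW}. Second, when $\omega$ is not Dini, we do not know whether the finite order hypothesis in (b) can be removed.

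\section{Definitions and Main Results}

We assume $n\ge3$ and write $k=n-2$. The planar statements follow by passing to $\Omega\times\RR$.

\begin{definition}(Graph domains and solutions)
A \emph{graph domain} is a set $\Omega=\{h>0\}$, where $h(y)=y_n-\varphi(y')$ and $\varphi:\RR^{n-1}\to\RR$ is $L$-Lipschitz. A \emph{solution} in a ball $B$ is a function in $C(B)$ which is harmonic in $\Omega\cap B$ and zero on $B\setminus\Omega$. We write $u\in\mathcal A(L,\omega)$ if $\varphi(0)=0$, $\varphi$ is $\omega$-convex on $\{|y'|<4\}$, and $u$ is a solution in $B_4$ which vanishes on no non-empty open subset of $\Omega\cap B_4$.
\end{definition}

In the setting of Theorem \ref{t:general}, for $x\in V$ and small $t$, the function $u(x+t\,\cdot)$ belongs after a rotation to $\mathcal A(L,C\omega(t\,\cdot))$. Theorems \ref{t:convex} and \ref{t:general}(b) will follow from a uniform estimate in this class.

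\begin{thm}(Technical Theorem)\label{t:tech}
There is $\kappa=\kappa(n,L)>0$, and for each $M$ there are $\epsilon_0,C>0$ depending only on $n,L,M$, such that the following holds. Suppose that
\begin{equation}\label{e:hyp}
u\in\mathcal A(L,\omega),\qquad\int_{B_4}u^2\le M\int_{B_\kappa}u^2,\qquad\omega(1)\le\epsilon_0.
\end{equation}
Then for $0<r\le1$,
\[
\Vol\big(B_r(\CC(u)\cap B_\kappa)\big)\le Cr^2\exp\Big(C\int_r^1\omega^2\frac{dt}t\Big).
\]
If $\int_0^1\omega^2\,dt/t<\infty$, then $\CC(u)\cap B_\kappa$ is $k$-rectifiable.
\end{thm}

We use the following known results. In (F1) and (F2) the constants depend only on $n$ and $L$; see \cite{JK} and \cite[Chapter 11]{CS}. Fact (F1) also holds on convex domains, with dimensional constants.

\begin{enumerate}
\item[(F1)] If $v$ is a solution in $B_2(z)$, then $|v|$ is subharmonic and, for some $\alpha_0>0$,
\[
\|v\|_{C^{0,\alpha_0}(B_1(z))}+\|\nabla v\|_{L^2(B_1(z))}\le C\|v\|_{L^2(B_2(z))}.
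\]
\item[(F2)] There is $\lambda_0\ge4$, which we take to be a power of $4$, with the following property. Let $x\in\partial\Omega$, and let $v_1,v_2\ge0$ be solutions in $B_{\lambda_0r}(x)$ with $v_2(x+re_n)>0$. Then in $\Omega\cap B_r(x)$,
\[
\frac{v_1}{v_2}\le C\frac{v_1(x+re_n)}{v_2(x+re_n)},\qquad\partial_nv_2\ge c\,\frac{v_2}h>0.
\]
\item[(F3)] \cite{NV1} If $v$ is non-constant and harmonic in $B_1$, and $\int_{B_1}|\nabla v|^2\le\Lambda\int_{\partial B_1}|v-v(0)|^2$, then $\Vol(B_r(\{\nabla v=0\})\cap B_{1/2})\le C(n,\Lambda)r^2$.
\end{enumerate}

For a measure $\nu$, put $\beta_\nu(y,t)^2=\inf_Pt^{-k-2}\int_{B_t(y)}\dist(z,P)^2d\nu(z)$, where $P$ ranges over affine $k$-planes.

\begin{enumerate}
\item[(F4)] (Discrete Reifenberg theorem \cite{NV2}) Let $B_{s_p}(p)$ be disjoint balls with centers in a ball of radius $R$ and with $s_p\le R$. Let $\nu=\sum s_p^k\delta_p$. If
\[
\int_{B_r(x)}\int_0^r\beta_\nu(y,t)^2\frac{dt}t\,d\nu(y)\le Jr^k\qquad\text{for all $x$ and all $r\le2R$},
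\]
then $\sum s_p^k\le C(n)(1+\sqrt J)R^k$.
\item[(F5)] \cite{AT} Let $E$ be a Borel set with $\HH^k(E)<\infty$, and let $\nu=\HH^k|_E$. If $\int_0^1\beta_\nu(y,t)^2\,dt/t<\infty$ for $\nu$-a.e.\ $y$, then $E$ is $k$-rectifiable.
\end{enumerate}

In \cite{NV2}, (F4) is stated for $J\le\delta(n)$. The general case follows on multiplying all radii by a suitable $\lambda\le1$, which multiplies $\nu$ by $\lambda^k$ and $J$ by $\lambda^{2k}$.

\subsection{Outline of the Paper}
Sections \ref{s:freq} and \ref{s:compact} treat the frequency function and blow-up limits. In Section \ref{s:second} we compare $u$ with solutions on the part of $\Omega$ which is visible from a boundary point. The frequency then fails to be monotone only by $\omega^2$ per scale, rather than by $\omega$. This yields doubling and a square function estimate for the failure of homogeneity.

Sections \ref{s:geom} and \ref{s:cover} convert that estimate into packing bounds. Controlling $\beta$-numbers by frequency pinching, and then applying (F4), is the strategy of \cite{NV2,DMSV}. Our covering is organized by the square function itself, so no monotone frequency is needed at interior critical points near the boundary. Section \ref{s:dim} proves Theorem \ref{t:general}(a), where the frequency may be unbounded. Section \ref{s:ex} contains the examples.

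\section{The Almgren Frequency Function}\label{s:freq}

For a solution $v$ in $B_R$, put
\[
H_v(r)=\int_{\partial B_r}v^2,\qquad D_v(r)=\int_{B_r}|\nabla v|^2,\qquad N_v(r)=\frac{rD_v(r)}{H_v(r)}.
\]
If $w$ is another solution on the same domain, testing the equation for $v$ with $w$ times a radial cutoff gives
\begin{equation}\label{e:green}
\int_{B_r}\nabla v\cdot\nabla w=\int_{\partial B_r}w\,\partial_rv\qquad\text{for a.e. }r.
\end{equation}
A set is \emph{star-shaped about $z$} if, together with $y$, it contains $z+t(y-z)$ for all $0<t\le1$. The next lemma is classical; compare \cite{AEK,KN}.

\begin{lem}(Monotonicity)\label{l:mono}
Let $v\not\equiv0$ be a solution in $B_R$, on a graph domain or a convex domain, and let $\Omega\cap B_R$ be star-shaped about $0$. Then for a.e.\ $r$,
\begin{equation}\label{e:mono}
(\log H)'=\frac{n-1+2N}r,\qquad N'\ge\frac2{rH}\int_{\partial B_r}(y\cdot\nabla v-Nv)^2.
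\end{equation}
For $s<r$ we have $\int_{B_r}v^2\le(r/s)^{n+2N(r)}\int_{B_s}v^2$. The function $\log\int_{B_r}v^2$ is convex in $\log r$, and if it is affine then $v$ is homogeneous.
\end{lem}

\begin{proof}
The first identity follows from \eqref{e:green}. Let $\eta\ge0$ be a radial cutoff. For small $t\ge0$, the function $v(y+t\eta(y)y)$ vanishes off $\Omega$, so its energy is at least that of $v$. Differentiating at $t=0$ gives
\[
\int(2-n)\eta|\nabla v|^2+|y|\,\partial_r\eta\,\big(2(\partial_rv)^2-|\nabla v|^2\big)\ge0.
\]
Letting $\eta\to\mathbf 1_{B_r}$, we get $rD'\ge(n-2)D+2r\int_{\partial B_r}(\partial_rv)^2$. With \eqref{e:green}, this proves \eqref{e:mono} wherever $H>0$. Since $H$ is non-decreasing, integrating the first identity shows that $H>0$ everywhere, and that $\log H$ is convex in $\log r$. The remaining claims follow from $\int_{B_r}v^2=\int_0^1rH(tr)\,dt$ and H\"older's inequality. In the case of equality, $N$ is constant.
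\end{proof}

\begin{lem}(Star-shaped sets)\label{l:star}
Let $\Omega$ be the domain of some $u\in\mathcal A(L,\omega)$.
\begin{enumerate}
\item[(a)] If $|z'|<1$, $r\le1$ and $h(z)\ge r\omega(r)$, then $\Omega\cap B_r(z)$ is star-shaped about $z$.
\item[(b)] For $x\in\partial\Omega\cap B_1$ there is a graph domain $\Omega_x^*\subset\Omega$, star-shaped about $x$, whose graph function satisfies $0\le\varphi^*(y')-\varphi(y')\le r\omega(r)$ for $|y'-x'|\le r\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), \eqref{e:semi} gives $h(ty+(1-t)z)\ge th(y)+(1-t)(h(z)-r\omega(r))$. For (b), translate $x$ to $0$ and put $\varphi^*(y')=\sup_{0<t\le1}\varphi(ty')/t$. This function is $L$-Lipschitz and satisfies $\varphi^*(ty')\le t\varphi^*(y')$ for $0<t\le1$. The bound follows from \eqref{e:semi}.
\end{proof}

Put $g_x(s)=\log\int_{B_{e^s}(x)}u^2$ and $I_x(s)=g_x(s+1)-g_x(s)$. By subharmonicity, $I_x\ge n$. The following argument, in which the center is moved, is well known; see \cite{T,LMNN,ZZ}.

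\begin{lem}(First order almost monotonicity)\label{l:first}
Let $u\in\mathcal A(L,\omega)$ with $\omega(1)\le1/200$. For $x\in\partial\Omega\cap B_1$ and $s\le-2$,
\[
\log I_x(s-1)\le\log I_x(s)+C\omega(e^{s+2}).
\]
\end{lem}

\begin{proof}
Let $r=e^{s+2}$, $z=x+r\omega(r)e_n$ and $\theta=50\,\omega(r)$. By inclusion of balls, $g_z(\sigma-\theta)\le g_x(\sigma)\le g_z(\sigma+\theta)$ for $|\sigma-s|\le1$. Since $g_z$ is convex on $(-\infty,s+2)$,
\[
\frac{I_x(s-1)}{1+2\theta}\le\frac{g_z(s+\theta)-g_z(s-1-\theta)}{1+2\theta}\le\frac{g_z(s+1-\theta)-g_z(s+\theta)}{1-2\theta}\le\frac{I_x(s)}{1-2\theta}.\qedhere
\]
\end{proof}

If $\omega$ is Dini, it follows that $I_x$ is bounded on the integers $s\le-2$. This proves Theorem \ref{t:general}(c).

From now on we write $d(p)=\dist(p,\partial\Omega)$.

\begin{lem}(Interior balls)\label{l:int}
Let $p\in\Omega$ and $d=d(p)$. Let $u$ be a solution in $B_{4d}(p)$ with $0<\int_{B_{4d}(p)}u^2\le M\int_{B_d(p)}u^2$. Then for $r\le d/4$,
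\[
\Vol\big(B_r(\CC(u)\cap B_{d/4}(p))\big)\le Cd^kr^2,
\]
where $C$ depends only on $n$, $M$ and the constants in (F1).
\end{lem}

\begin{proof}
Normalize so that $d=1$ and $\int_{B_1(p)}u^2=1$. By (F1), the energy and the H\"older norm of $u$ on $B_1(p)$ are bounded. On $\partial B_1(p)$, the function $u$ has a zero and $\max|u|\ge c$. Hence $\int_{\partial B_1(p)}|u-u(p)|^2\ge c$, and (F3) applies.
\end{proof}

\section{Compactness}\label{s:compact}

A \emph{blow-up sequence} consists of graph domains $\Omega_j$ with $0\in\partial\Omega_j$, and solutions $u_j$ in $B_{R_j}$, where $R_j\to\infty$. We require that $\int_{B_1}u_j^2=1$, and that $\int_{B_R}u_j^2\le CR^C$ for $1\le R\le R_j$, with $C$ and $L$ independent of $j$.

\begin{lem}(Compactness)\label{l:compact}
Every blow-up sequence has a subsequence along which $\varphi_j\to\varphi_\infty$ and $u_j\to u_\infty$ locally uniformly, and $u_j\to u_\infty$ smoothly inside $\Omega_\infty$. The limit is a non-zero solution in $\RR^n$ of polynomial growth. If $p_j\in\CC(u_j)$ and $p_j\to p$, then $p\in\CC(u_\infty)$.
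\end{lem}

\begin{proof}
The convergence follows from (F1), and the last claim is clear when $p\in\Omega_\infty$. Suppose that $p\in\partial\Omega_\infty\setminus\Sg(u_\infty)$. After a change of sign, $u_\infty>0$ in $\Omega_\infty\cap B_{2t}(p)$ for some $t>0$. Let $v_j^\pm$ be harmonic in $\Omega_j\cap B_t(p)$ with boundary values $u_j^\pm$. Then $u_j=v_j^+-v_j^-$, and $v_j^-\to0$ uniformly.

Choose $x_j\in\partial\Omega_j$ tending to $p$, and let $r=t/(2\lambda_0)$. Then $v_j^+(x_j+re_n)\to u_\infty(p+re_n)>0$. By (F2), for large $j$ we have $u_j>0$ in $\Omega_j\cap B_r(x_j)$, and hence $\partial_nu_j>0$ in $\Omega_j\cap B_{r/\lambda_0}(x_j)$. So $\CC(u_j)$ misses $B_{r/\lambda_0}(x_j)$, a contradiction.
\end{proof}

\begin{lem}(Rigidity)\label{l:rigid}
Let $v\not\equiv0$ be a solution in $\RR^n$ of polynomial growth, and let $O\subset\Omega$ be non-empty and open.
\begin{enumerate}
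\item[(a)] If $\partial_ev=cv$ in $O$, then $v$ and $\Omega$ are invariant in the direction $e$. If this holds for $n-1$ independent vectors $e$, then $\CC(v)=\emptyset$.
\item[(b)] If $(y-z)\cdot\nabla v=cv$ in $O$, then $v$ is homogeneous of degree $c>0$ about $z$, and $\Omega$ is a cone with vertex $z$. If this holds for points $z_0,\dots,z_k$ spanning a $k$-plane $P$, then $\CC(v)\subset P$.
\end{enumerate}
The constant $c$ may depend on $e$ or $z$.
\end{lem}

\begin{proof}
Each identity extends to $\Omega$ by analyticity. It therefore holds a.e.\ in $\RR^n$ and can be integrated. The domain $\Omega$ is the interior of the support of $v$, so it inherits the symmetries of $v$.

In (a), $v(y+te)=\exp(ct)v(y)$, and polynomial growth forces $c=0$. With $n-1$ such directions, $\Omega$ is a half-space on which $v$ is linear.

In (b), $c>0$ because $v$ is continuous and non-constant. Subtracting the identities for the points $z_i$ and using (a), we see that $v$ is invariant along $P$. So $\Omega$ is a wedge with edge $P$, and $v=A\rho^c\sin(c\vartheta)$ in polar coordinates about $P$. This function has no critical points in $\Omega$, and its zeros in $\Omega$ can accumulate on $\partial\Omega$ only at $P$.
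\end{proof}

\section{Uniform Frequency Bounds}\label{s:second}

Write $\lambda_1=4\lambda_0=4^m$, and fix $\kappa=1/(64\lambda_1^2)$. Throughout this section, $u\in\mathcal A(L,\omega)$ and $\omega(1)\le1$.

\begin{lem}(Replacement)\label{l:replace}
Let $x\in\partial\Omega\cap B_1$ and $\lambda_1r\le1$. There is a solution $v$ in $B_r(x)$ on the domain $\Omega_x^*$ such that
\[
\|u-v\|_{L^2(B_r(x))}+\|h\nabla(u-v)\|_{L^2(B_{r/2}(x))}\le C(n,L)\,\omega(r)\|u\|_{L^2(B_{\lambda_1r}(x))}.
\]
\end{lem}

\begin{proof}
Put $\theta=\omega(r)$, and rescale so that $x=0$, $r=1$ and $\|u\|_{L^2(B_{\lambda_1})}=1$. If $\theta=0$, take $v=u$. Otherwise, let $G$ be harmonic in $\Omega\cap B_{2\lambda_0}$ with boundary values $|u|$. Then $|u|\le G\le C$, and by (F2), $\partial_nG\ge cG/h$ in $\Omega\cap B_2$. So the function
\[
b(y)=G(y+\theta e_n)-G(y)
\]
is harmonic and non-negative in $\Omega\cap B_1$, and $b\ge cG/3\ge c|u|/3$ where $0\le h\le2\theta$. Moreover, $\|b\|_{L^2(\Omega\cap B_1)}\le\theta\|\nabla G\|_{L^2(B_2)}\le C\theta$.

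Let $\chi:\RR\to[0,1]$ be continuous, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $v$ be harmonic in $\Omega_x^*\cap B_1$ with boundary values $\chi(h/\theta)u$. These values vanish on $\partial\Omega_x^*$, where $h\le\theta$. By the maximum principle, $|u-v|\le Cb$ in $\Omega_x^*\cap B_1$. The same bound holds on $(\Omega\setminus\Omega_x^*)\cap B_1$, where $v=0$. This bounds the first term.

For the second term, use $h\le(h-\theta)_++\theta$. The function $u-v$ is harmonic where $h>\theta$, so Caccioppoli's inequality gives $\|(h-\theta)_+\nabla(u-v)\|_{L^2(B_{1/2})}\le C\|u-v\|_{L^2(B_1)}$. Finally, $\|\nabla(u-v)\|_{L^2(B_{1/2})}\le C$ by (F1).
\end{proof}

Fix $x\in\partial\Omega\cap B_1$ and take it as the origin. For $j\ge0$, let $r_j=4^{-j}/\lambda_1$ and $\omega_j=\omega(r_j)$. Let $v_j$ be the replacement in $B_{r_j}$, and let $N_j$ be its frequency. All the $v_j$ are solutions on the same domain $\Omega_x^*$. Define
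\[
a_j=\int_0^12\sigma\,N_j\big((1+\sigma)r_j/4\big)\,d\sigma,\qquad A_j=B_{3r_j/8}\setminus B_{3r_j/32},
\]
and consider the doubling condition
\begin{equation}\tag{$D_j$}
\int_{B_{\lambda_1r_j}}u^2\le M'\int_{B_{r_j/16}}u^2.
\end{equation}

\begin{lem}(Second order almost monotonicity)\label{l:second}
There are constants $C,C_1$, depending on $n,L,M'$, with the following property. If $(D_j)$ holds and $\omega_j\le1/C$, then $a_j\le C$,
\[
\epsilon_j:=a_j-a_{j+1}+C_1\omega_j^2\ge\omega_j^2,
\]
and
\begin{equation}\label{e:annulus}
\int_{A_j}|y\cdot\nabla u-a_ju|^2h^2\le C\epsilon_jr_j^2\int_{B_{r_j}}u^2.
\end{equation}
\end{lem}

\begin{proof}
Rescale so that $r_j=16$ and $\|u\|_{L^2(B_1)}=1$. Put $v=v_j$ and $w=v_{j+1}-v_j$. Then $w$ is a solution in $B_4$ with $\|w\|_{L^2(B_4)}\le C\omega_j$. By (F1), $D_w+H_w\le C\omega_j^2$ on $[1,2]$, and $D_v+H_v\le C$ on $[1,8]$. By Lemma \ref{l:replace} and the monotonicity of $H$, we have $H_v\ge c$ on $[1,8]$ and $H_{v+w}\ge c$ on $[1,2]$. In particular, $a_j\le C$.

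By \eqref{e:green}, for a.e.\ $r\in[1,2]$,
\[
H_{v+w}\,(N_{j+1}-N_j)=2\int_{\partial B_r}(y\cdot\nabla v-N_jv)\,w+rD_w-N_jH_w.
\]
The term which is linear in $w$ is controlled by \eqref{e:mono}. Thus
\[
N_{j+1}-N_j\le C\omega_j(N_j')^{1/2}+C\omega_j^2.
\]
Set $r=1+\sigma$, multiply by $2\sigma$, and integrate over $[0,1]$. We have
\[
\int_0^12\sigma N_j(1+\sigma)\,d\sigma=N_j(2)-\int_0^1\sigma^2N_j'(1+\sigma)\,d\sigma,
\]
so Young's inequality gives
\[
a_{j+1}\le N_j(2)-\frac12\int_0^1\sigma^2N_j'(1+\sigma)\,d\sigma+C\omega_j^2\le N_j(2)-\frac18\big(N_j(2)-N_j(\tfrac32)\big)+C\omega_j^2.
\]
On the other hand, monotonicity gives $a_j\ge N_j(2)+\frac34(N_j(6)-N_j(2))$. With $C_1=C+1$, we conclude that
\[
\omega_j^2\le\epsilon_j\le C,\qquad N_j(6)-N_j(\tfrac32)\le8\epsilon_j,\qquad0\le a_j-N_j(2)\le\epsilon_j.
\]
Integrating \eqref{e:mono} over $[\frac32,6]$ now gives $\int_{A_j}|y\cdot\nabla v-a_jv|^2\le C\epsilon_j$. After inserting the bounded weight $h^2$, Lemma \ref{l:replace} lets us replace $v$ by $u$ at the cost $C\omega_j^2\le C\epsilon_j$.
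\end{proof}

If $\sum\omega_j^2$ is small, the lemma prevents $a_j$ from growing. In fact, it suffices that $\sup\omega_j$ be small. For almost harmonic functions in the interior, the frequency cannot climb through non-integer values; see \cite{HJ,JW}. Here the spectra of a nested family of cones play the role of the integers.

\begin{prop}(Doubling)\label{p:doubling}
Assume \eqref{e:hyp}, with $\epsilon_0(n,L,M)$ small. There is $M'=M'(n,L,M)$ such that $(D_j)$ holds for all $j\ge0$ at every $x\in\partial\Omega\cap B_{3\kappa}$.
\end{prop}

\begin{proof}
Since $r_m/16=4\kappa$, conditions $(D_0),\dots,(D_m)$ hold with constant $M$. Hence $a_0\le A=A(n,L,M)$. Put $\Gamma=(16\lambda_1)^{n/2+A+1}$ and $M'=\max\{M,4\Gamma^2\}$.

Suppose that $(D_i)$ holds and $a_i\le A+1$. Then $N_i(r_i/4)\le A+1$, and Lemmas \ref{l:mono} and \ref{l:replace} give
\[
\|u\|_{L^2(B_{r_i/4})}\le\Gamma\|u\|_{L^2(B_{r_i/(64\lambda_1)})}+C(1+\Gamma)\epsilon_0\sqrt{M'}\,\|u\|_{L^2(B_{r_i/4})}.
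\]
For small $\epsilon_0$, this implies $(D_{i+m+1})$. It therefore suffices to show that $a_j\le A+1$ for all $j$.

Suppose that this fails along a sequence of examples with $\omega(1)\to0$. For each example and each rational $\gamma\in(A,A+1)$, let $j=j(\gamma)$ be the first index with $a_{j+1}>\gamma$. Then $(D_i)$ holds for all $i\le j$, and $a_{i+1}\le a_i+C_1\omega(1)^2$ for these $i$. So, along the sequence,
\[
j\to\infty,\qquad a_j\to\gamma,\qquad\epsilon_j\to0.
\]
The normalized functions $u(r_j\,\cdot)$ form a blow-up sequence. After passing to a diagonal subsequence, they converge for every rational $\gamma\in(A,A+1)$. By \eqref{e:annulus} and Lemma \ref{l:rigid}(b), the limit is homogeneous of degree $\gamma$ on a cone $\mathcal K_\gamma$. Thus $\gamma(\gamma+n-2)$ is a Dirichlet eigenvalue of $\mathcal K_\gamma\cap\partial B_1$, say the $i(\gamma)$-th.

By Lemma \ref{l:star}(b), $\mathcal K_\gamma$ is also the limit of $\Omega_x^*/r_{j(\gamma)}$. Since $\Omega_x^*$ is star-shaped and $j(\gamma)$ is non-decreasing in $\gamma$, we have $\mathcal K_\gamma\subset\mathcal K_{\gamma'}$ for $\gamma<\gamma'$. Dirichlet eigenvalues do not increase when the domain grows, so $i(\gamma)<i(\gamma')$. But there is no strictly increasing map from the rationals of an interval to $\mathbb N$.
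\end{proof}

From here until the end of the proof of Theorem \ref{t:tech}, we assume \eqref{e:hyp}, and constants depend on $n,L,M$. By the proposition, $\int_{B_{2r}(x)}u^2\le M'\int_{B_r(x)}u^2$ for $x\in\partial\Omega\cap B_{3\kappa}$ and $r\le1/2$.

Call $B_t(p)$ \emph{admissible} if $p\in\overline\Omega\cap B_\kappa$ and $10^{-4}d(p)\le t\le\kappa$. For such a ball and $\lambda\ge1$,
\begin{equation}\label{e:adm}
\int_{B_{\lambda t}(p)\cap B_4}u^2\le C_\lambda\int_{B_t(p)}u^2.
\end{equation}
Indeed, let $x$ be a nearest boundary point to $p$, let $z=p+\frac t2e_n$, and let $s=2(t+d(p))$. Doubling at $x$ and \eqref{e:hyp} bound both the left side and $\int_{B_{2s}(z)}u^2$ by multiples of $\int_{B_s(z)}u^2$. If $\epsilon_0\le10^{-6}$, then $\Omega\cap B_{2s}(z)$ is star-shaped about $z$. So Lemma \ref{l:mono} gives $\int_{B_s(z)}u^2\le C\int_{B_{t/2}(z)}u^2$, which proves \eqref{e:adm}.

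\begin{definition}(Failure of homogeneity)
For an admissible ball $B=B_t(p)$ and $z\in\RR^n$, let
\[
Q_B(z)=\min_{c\in\RR}\frac{\int_B|(y-z)\cdot\nabla u-cu|^2h^2\,dy}{t^2\int_Bu^2},\qquad q(p,t)=Q_{B_t(p)}(p).
\]
\end{definition}

Minimizing over $c$ is an orthogonal projection. Hence $Q_B(z)=\|\Phi_B(z)\|^2$ for an \emph{affine} map $\Phi_B$ from $\RR^n$ to a Hilbert space. By (F1) and \eqref{e:adm},
\begin{equation}\label{e:Q}
\operatorname{Lip}(\Phi_B)\le C/t,\qquad Q_B\le CQ_{B'}
\end{equation}
whenever $B'\supset B$ is admissible and has radius at most $10t$.

\begin{cor}(Square function estimate)\label{c:square}
Let $R_0=10^{-5}\kappa$. If $p\in\overline\Omega\cap B_\kappa$ and $10^{-4}d(p)\le r\le R_0$, then
\[
\int_r^{R_0}q(p,t)\frac{dt}t\le C+C\int_r^1\omega^2\frac{dt}t.
\]
\end{cor}

\begin{proof}
Take a nearest boundary point to $p$ as the origin. Given $t\in[r,R_0]$, let $j$ be the largest index with $(10^4+1)t\le3r_j/8$. The annuli $A_i$, $i\ge j$, cover $B_t(p)\setminus\{0\}$, and $|h|\le Cr_i$ on $A_i$. Moreover, $0\le a_i\le C$ and $|a_i-a_{i+1}|\le C\epsilon_i$. Choose $c=a_j$ in the definition of $Q_{B_t(p)}(0)$. By \eqref{e:annulus}, \eqref{e:adm} and \eqref{e:Q},
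\[
q(p,t)\le C\frac{d(p)^2}{t^2}+C\sum_{i\ge j}16^{j-i}\big(\epsilon_i+|a_i-a_j|\big)\le C\frac{d(p)^2}{t^2}+C\sum_{i\ge j}16^{j-i}\epsilon_i.
\]
Now integrate in $t$, using $\epsilon_i\le C$ and the telescoping bound $\sum_{i\le J}\epsilon_i\le a_0+C_1\sum_{i\le J}\omega_i^2$.
\end{proof}

\section{Geometric Control}\label{s:geom}

\begin{lem}(Distance to a plane)\label{l:plane}
There are $t_0,C>0$ with the following property. If $B=B_t(p)$ is admissible, $p\in\CC(u)$ and $t\le t_0$, then there is an affine $k$-plane $P$ such that
\[
\dist(z,P)^2\le Ct^2Q_B(z)\qquad\text{for all }z\in\RR^n.
\]
\end{lem}

\begin{proof}
Let $\Psi$ be the linear part of $\Phi_B$, and let $z_0$ minimize $Q_B$. Then $Q_B(z)\ge\|\Psi(z-z_0)\|^2$. It suffices to bound below the two largest singular values of $t\Psi$, for we can then take $P$ through $z_0$ and parallel to the other $k$ singular directions.

Suppose that there is no such bound. Take a sequence of counterexamples with $t\to0$, rescale by $t$ about a nearest boundary point to $p$, and normalize. We obtain a blow-up sequence $u_j$, unit balls $B_1(p_j)$ with bounded centers, and $n-1$ orthonormal vectors $e$, depending on $j$, for which
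\[
\int_{B_1(p_j)}|\partial_eu_j-c_{e,j}u_j|^2h_j^2\to0.
\]
Pass to a convergent subsequence. The constants $c_{e,j}$ are bounded, since $u_\infty$ vanishes on no open subset of $\Omega_\infty$. So Lemma \ref{l:rigid}(a) gives $\CC(u_\infty)=\emptyset$. But $\lim p_j\in\CC(u_\infty)$ by Lemma \ref{l:compact}.
\end{proof}

We say that points $z_0,\dots,z_l$ are \emph{$s$-independent} if each $z_i$, $i\ge1$, has distance at least $s$ from the affine span of the preceding points.

\begin{lem}(Cone-splitting)\label{l:split}
For all $\rho,\tau>0$ there is $\eta>0$ with the following property. Let $B=B_t(p)$ be admissible, with $p\in\CC(u)$ and $t\le\eta$. If $z_0,\dots,z_k\in B$ are $\rho t$-independent and $Q_B(z_i)\le\eta$ for each $i$, then $p$ lies within $\tau t$ of their affine span.
\end{lem}

\begin{proof}
Otherwise, let $\eta\to0$ and rescale as in the previous proof. The points $z_i$ converge to points spanning a $k$-plane $P$, and each of these satisfies the hypothesis of Lemma \ref{l:rigid}(b) for $u_\infty$. The centers converge to a point of $\CC(u_\infty)\subset P$, a contradiction.
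\end{proof}

\section{The Covering and its Properties}\label{s:cover}

We fix a radius $R_1\le\min\{t_0,R_0/4\}$, which will be decreased once more below.

\begin{lem}(Packing with small square function)\label{l:small}
There are $\delta,C_0>0$, independent of $R_1$, with the following property. Let $R\le R_1$, and let $S\subset\CC(u)\cap B_\kappa$ be a finite set contained in a ball of radius $R$. Suppose that the balls $B_{s_p/5}(p)$, $p\in S$, are disjoint, that $d(p)/100\le s_p\le R$, and that $\int_{s_p}^Rq(p,t)\,dt/t\le\delta$. Then $\sum s_p^k\le C_0R^k$.
\end{lem}

\begin{proof}
Let $\nu=\sum s_p^k\delta_p$. Call a ball \emph{crowded} if it contains at least two points of $S$. In a crowded ball of radius $t$, every $p\in S$ has $s_p\le10t$. Hence the supremum $X$ of $\nu(B_t(x))/t^k$ over crowded balls with $t\le R$ is finite.

Let $y\in S$ and $t\le R/10$. If $B_t(y)$ is not crowded, then $\beta_\nu(y,t)=0$. If it is crowded, then it is admissible, and Lemma \ref{l:plane} and \eqref{e:Q} give
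\begin{equation}\label{e:beta}
\beta_\nu(y,t)^2\le Ct^{-k}\int_{B_t(y)}q(p,10t)\,d\nu(p).
\end{equation}
In that case $B_t(p)$ is also crowded for each $p\in S\cap B_t(y)$. So for $r\le R/10$, Fubini's theorem gives
\[
\int_{B_r(x)}\int_0^r\beta_\nu^2\,\frac{dt}t\,d\nu\le CX\int_{B_{2r}(x)}\int_{s_p/10}^{R/10}q(p,10t)\frac{dt}t\,d\nu(p)\le CX\delta\,\nu(B_{2r}(x)).
\]
The left side vanishes unless $B_{2r}(x)$ is crowded, so it is always at most $CX^2\delta r^k$.

Apply (F4), with radii $s_p/10$, to the points of a crowded ball of radius $t\le R/20$. The measure of that ball is at most $C(1+X\sqrt\delta)t^k$. A ball of radius between $R/20$ and $R$ is covered by $C(n)$ balls of radius $R/20$, each of which is crowded or has measure at most $R^k$. Hence $X\le C(1+X\sqrt\delta)$. For small $\delta$ we get $X\le C$, which proves the lemma.
\end{proof}

A \emph{packing} is a finite family of disjoint balls $B_{r_p}(p)$, $p\in S\subset\CC(u)\cap B_\kappa$, with $d(p)/100\le r_p\le1$.

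\begin{prop}(Packing)\label{p:pack}
Let $R\le R_1$ and $E\ge0$. Suppose that the centers of a packing lie in a ball of radius $R$, and that
\begin{equation}\label{e:budget}
r_p\le R,\qquad\int_{r_p}^{4R}q(p,t)\frac{dt}t\le E\qquad\text{for all }p.
\end{equation}
Then $\sum r_p^k\le Ce^{CE}R^k$.
\end{prop}

\begin{proof}
Fix the packing, and regard $R$ and $E\in\RR$ as variables. Let $F(E)$ be the supremum of $R^{-k}\sum_{p\in S'}r_p^k$ over all $R\le R_1$ and all $S'\subset S$ which lie in a ball of radius $R$ and satisfy \eqref{e:budget}. Then $F\le\#S$, and $F(E)=0$ for $E<0$. It suffices to find $\epsilon,C>0$, independent of the packing, such that
\begin{equation}\label{e:rec}
F(E)\le C+CF(E-\epsilon).
\end{equation}
We will choose $\rho\le1/4$ and $\tau\le1$ first, and then $\epsilon$ and $R_1$.

Take such $R$ and $S'$. For $p\in S'$, let $s_p$ be the smallest $s\in[r_p,R]$ with $\int_s^Rq(p,t)\,dt/t\le\delta$. By Vitali's lemma, there is $S''\subset S'$ such that the balls $B_{s_p/5}(p)$, $p\in S''$, are disjoint and the balls $B_{s_p}(p)$, $p\in S''$, cover $S'$. By Lemma \ref{l:small},
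\begin{equation}\label{e:stop}
\sum_{p\in S''}s_p^k\le C_0R^k.
\end{equation}

Fix $p\in S''$ and put $s=s_p$. We estimate $\sum r_z^k$ over $z\in S'\cap B_s(p)$. By disjointness, $r_z\le s$ for all these $z$. If $s=r_p$, the only such point is $p$, and the sum is $s^k$. Otherwise
\begin{equation}\label{e:delta}
\int_s^Rq(p,t)\frac{dt}t=\delta,
\end{equation}
and we divide the points $z$ into three classes.

\emph{Class 1: $r_z>\rho s$.} There are at most $C\rho^{-n}$ such points, and they contribute at most $C\rho^{-n}s^k$.

\emph{Class 2: $r_z\le\rho s$ and $\int_s^{4R}q(z,t)\,dt/t>\epsilon$.} These points satisfy \eqref{e:budget} with $\rho s$ and $E-\epsilon$ in place of $R$ and $E$. Covering $B_s(p)$ by balls of radius $\rho s$, we see that they contribute at most $C\rho^{-n}F(E-\epsilon)s^k$.

\emph{Class 3: the remaining points.} We claim that this class contains no $\rho s$-independent points $z_0,\dots,z_k$. Suppose that it does. For $s\le t\le R$ and $2t\le t'\le4t$ we have $B_t(p)\subset B_{t'}(z_i)$, so $Q_{B_t(p)}(z_i)\le Cq(z_i,t')$. Therefore
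\[
Q_{B_s(p)}(z_i)+\int_s^RQ_{B_t(p)}(z_i)\frac{dt}t\le C\epsilon.
\]
If $\epsilon$ and $R_1$ are small, Lemma \ref{l:split} puts $p$ within $\tau s$ of an affine combination of the $z_i$. Its coefficients are bounded in terms of $\rho$. Since $\Phi_{B_t(p)}$ is affine and $(C/t)$-Lipschitz,
\[
q(p,t)\le C_\rho\sum_iQ_{B_t(p)}(z_i)+C\tau^2\frac{s^2}{t^2}.
\]
With \eqref{e:delta}, this gives $\delta\le C_\rho\epsilon+C\tau^2$, which is false if $\tau$ and then $\epsilon$ are small. The claim follows.

So Class 3 lies within $\rho s$ of a $(k-1)$-plane, and is covered by $C(n)\rho^{1-k}$ balls of radius $\rho s$. It contributes at most $C(n)\rho F(E)s^k$.

Summing over $p\in S''$ and using \eqref{e:stop}, we get
\[
F(E)\le C_0\big[C\rho^{-n}(1+F(E-\epsilon))+C(n)\rho F(E)\big].
\]
Choosing $\rho$ with $C_0C(n)\rho\le1/2$ proves \eqref{e:rec}.
\end{proof}

\subsection{Proof of Theorem \ref{t:tech}}
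For $p\in\CC(u)\cap B_\kappa$, put $r_p=\max\{r,d(p)/100\}$. Vitali's lemma gives a packing such that the balls $B_{5r_p}(p)$ cover $\CC(u)\cap B_\kappa$. Only boundedly many of its balls have $r_p>R_1$. To treat the others, cover $B_\kappa$ by balls of radius $R_1$, and apply Corollary \ref{c:square} and Proposition \ref{p:pack}. This gives
\[
\sum r_p^k\le C\exp\Big(C\int_r^1\omega^2\frac{dt}t\Big).
\]
Moreover, $\Vol(B_r(\CC(u)\cap B_{5r_p}(p)))\le Cr_p^kr^2$. This is trivial if $r_p=r$, and otherwise it follows from Lemma \ref{l:int} and \eqref{e:adm}. Summing over $p$ proves the volume estimate.

Now suppose that $\int_0^1\omega^2\,dt/t<\infty$, and let $\nu$ be the restriction of $\HH^k$ to $\Sg(u)\cap B_\kappa$. By Corollary \ref{c:square}, $\int_0^{R_0}q(p,t)\,dt/t$ is bounded on this set. Proposition \ref{p:pack}, applied to packings with equal radii tending to $0$, gives $\nu(B_R(x))\le C'R^k$ for all $x$ and all $R\le R_1$. Estimate \eqref{e:beta} holds for this measure too, with the same proof. By Fubini's theorem, $\int\int_0^{R_1/10}\beta_\nu^2\,\frac{dt}t\,d\nu<\infty$. So $\Sg(u)\cap B_\kappa$ is rectifiable by (F5). The interior critical set is a real analytic set of dimension at most $k$, and is therefore rectifiable. \qed

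\subsection{Proof of Theorem \ref{t:convex}}
By Lemma \ref{l:mono}, $\int_{B_2}u^2\le C(n,\Lambda)\int_{B_{1/4}}u^2$. We use only the weaker bound with $B_{1/2}$ on the right, which in the planar case passes to $\Omega\times\RR$.

For $z\in\overline\Omega\cap B_{1/2}$, it follows that $\int_{B_{3/2}(z)}u^2\le C\int_{B_1(z)}u^2$. Since $\Omega$ is star-shaped about $z$, Lemma \ref{l:mono} gives
\begin{equation}\label{e:convdoub}
\int_{B_{\lambda t}(z)}u^2\le C(n,\Lambda,\lambda)\int_{B_t(z)}u^2\qquad\text{whenever }\lambda t\le3/2.
\end{equation}
Next,
\[
\sup_{B_1}u^2\le C\int_{B_2}u^2\le C\int_{B_1}u^2\le C\Vol(\Omega\cap B_1)\sup_{B_1}u^2.
\]
So the convex set $\Omega\cap B_1$ has volume at least $c(n,\Lambda)$, and hence contains a ball of radius $c'(n,\Lambda)$. Consequently there are $L$ and $t_1$, depending on $n$ and $\Lambda$, such that for every $x\in\partial\Omega\cap B_{1/2}$ a rotation of $u(x+t_1\,\cdot)$ lies in $\mathcal A(L,0)$.

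By \eqref{e:convdoub}, Theorem \ref{t:tech} applies to these functions. Boundedly many of the balls $B_{\kappa t_1}(x)$ cover the points of $B_{1/4}$ with $d<\kappa t_1/2$. The rest of $\Omega\cap B_{1/4}$ is covered by boundedly many balls to which Lemma \ref{l:int} applies. \qed

\subsection{Proof of Theorem \ref{t:general}(b)}
If $u$ vanishes to finite order at $x$, then
\[
\liminf_{t\to0}\frac{\int_{B_{4t}(x)}u^2}{\int_{B_{\kappa t}(x)}u^2}<\infty.
\]
Since $\omega(0^+)=0$, a rotation of $u(x+t\,\cdot)$ satisfies \eqref{e:hyp} for some $M$ and some small $t$. Apply Theorem \ref{t:tech}, and cover $K$ by finitely many of the balls $B_{\kappa t}(x)$. \qed

\section{Estimates Without a Frequency Bound}\label{s:dim}

We now prove Theorem \ref{t:general}(a). The statement is local. So we fix $u\in\mathcal A(L,\omega)$ with $\omega(1)\le1/200$, and estimate the dimension of
\[
Y=\{p\in\CC(u)\cap B_{1/4}:h(p)<10^{-4}\}.
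\]
For $p\in Y$, put $\bar p=p-h(p)e_n\in\partial\Omega$. Constants may now depend on $u$.

The index $I_x$ need not be bounded, so we work with its logarithm. By continuity, $I_x(-2)$ is bounded for $x\in\partial\Omega\cap B_{1/2}$. Since $I_x\ge n$ and $\omega(0^+)=0$, Lemma \ref{l:first} shows that, uniformly in these $x$,
\begin{equation}\label{e:var}
\log I_x(-S)+\sum_{-S<s\le-2}|\log I_x(s)-\log I_x(s-1)|=o(S)
\end{equation}
as the integer $S$ tends to infinity.

For $p\in Y\cap\Omega$ and $e^s\le d(p)$, put $\tilde g_p(s)=\log\int_{B_{e^s}(p)}|\nabla u|^2$. Expansion in spherical harmonics shows that $\tilde g_p$ is convex, and that it is affine only if $\nabla u$ is homogeneous about $p$. Let $\tilde I_p(s)=\tilde g_p(s+1)-\tilde g_p(s)\ge n$.

\begin{lem}(From the boundary to the interior)\label{l:transfer}
We have $\log\tilde I_p(s)=o(S)$ as $S\to\infty$, uniformly for $p\in Y$ with $d(p)\ge e^{-S}$ and for $e^{s+1}\le d(p)$.
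\end{lem}

\begin{proof}
Put $t_j=10^{-j}h(p)$. Let $W_j$ be the ball with center $\bar p+t_je_n$ and radius $t_j/(100(1+L))$. Define
\[
\mu_j=\sup_{B_{2t_j}(\bar p)}|u|,\qquad w_j=\sup_{W_j}|u|,\qquad\xi_j=\sup_{W_j}|u-u(p)|,\qquad\mathcal N=2+\log\frac{\mu_{-1}}{\mu_0}.
\]
By (F1) and \eqref{e:var}, $\log\mathcal N=o(S)$. There is $\alpha\in(0,1)$ such that, for $j\ge0$,
\begin{equation}\label{e:three}
\mu_j\le Cw_j^\alpha\mu_{j-1}^{1-\alpha},\qquad\xi_{j+1}\le C\xi_j^\alpha\mu_{-1}^{1-\alpha}.
\end{equation}
The first inequality follows from Lemmas \ref{l:mono} and \ref{l:star}(a), applied in the ball of radius $10t_j$ concentric with $W_j$. The second follows from the interior three-ball inequality along a chain of boundedly many balls. In particular, $w_0\ge e^{-C\mathcal N}\mu_{-1}$.

Suppose that $\xi_j\le w_0/4$ for all $j\le J$. Then $w_0/2\le w_j\le2w_0$ for these $j$. So the numbers $y_j=\log(2\mu_j/w_0)$ satisfy
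\[
0\le y_j\le(1-\alpha)y_{j-1}+C,\qquad y_{-1}\le C\mathcal N.
\]
Thus $y_j\le C$ once $j\ge C\log\mathcal N$. But $\mu_{j+l}\le C10^{-\alpha_0l}\mu_j$ by (F1), so $y_j$ becomes negative after boundedly many further steps. Hence $J\le C\log\mathcal N$.

We conclude that $\xi_j>w_0/4$ for some $j\le C\log\mathcal N$. Iterating the second inequality in \eqref{e:three} gives $\xi_0\ge\exp(-\mathcal N^C)\mu_{-1}$. Write $d=d(p)$. By interior estimates and (F1),
\[
\int_{B_{d/e}(p)}|\nabla u|^2\ge cd^{n-2}\xi_0^2,\qquad\int_{B_d(p)}|\nabla u|^2\le Cd^{n-2}\mu_{-1}^2.
\]
Since $\tilde I_p$ is non-decreasing, we obtain $\tilde I_p(s)\le\mathcal N^C$.
\end{proof}

The density $\Theta_x(s)=e^{-ns}\Vol(\Omega_x^*\cap B_{e^s}(x))$ is bounded and monotone in $s$. Let $T\ge2$ be an integer. We call an integer $s$ \emph{$T$-good} for $p\in Y$ if one of the following holds.
\begin{enumerate}
\item[(B)] $h(p)\le e^{s-T}$, $s\le-2T$, and each of $\log I_{\bar p}$ and $\Theta_{\bar p}$ oscillates by at most $1/T$ on the integers of $[s-T,s+T]$.
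\item[(I)] $d(p)\ge e^{s+T+1}$, and $\log\tilde I_p$ oscillates by at most $1/T$ on the same integers.
\end{enumerate}
At most $4T+C$ integers $s\le0$ fail the size conditions of both (B) and (I). By \eqref{e:var}, Lemma \ref{l:transfer}, and the monotonicity of $\Theta_{\bar p}$ and $\tilde I_p$, we therefore have, for fixed $T$ and uniformly in $p\in Y$,
\begin{equation}\label{e:bad}
\#\{s\in\mathbb Z\cap[-S,0]:s\text{ is not $T$-good for }p\}=o(S).
\end{equation}

The next lemma is modeled on the simplex and hyperplane lemmas of Logunov \cite{Lo}; see \cite{FG} for related codimension two results in the interior. We use the classical Carleman estimate
\begin{equation}\label{e:carleman}
\big\||y|^{-\tau}f\big\|_{L^2}\le4\big\||y|^{2-\tau}\Delta f\big\|_{L^2},\qquad f\in C_c^\infty(\RR^n\setminus\{0\}),\quad\tau-\tfrac n2\in\mathbb N+\tfrac12.
\end{equation}
It follows from Plancherel's theorem in $s=\log|y|$, since $|y|^2\Delta$ acts on spherical harmonics of degree $l$ as $(\partial_s-l)(\partial_s+l+n-2)$.

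\begin{lem}(Flatness at good scales)\label{l:flat}
For every $\rho>0$ there is $T$ with the following property. For each integer $s$ and each ball $B$ of radius $e^s$, the points of $Y\cap B$ for which $s$ is $T$-good lie within $\rho e^s$ of a $k$-plane.
\end{lem}

\begin{proof}
Otherwise, along a sequence $T\to\infty$, we find $\rho e^s$-independent points $p_0,\dots,p_{n-1}\in Y\cap B$ for which $s$ is $T$-good. We suppress the index of the sequence and pass to subsequences freely. For large $T$, the points are all of type (B) or all of type (I). Rescale $B$ to unit size, and translate so that the $p_i$ converge to points $x_i$ with barycenter $0$. These points span a hyperplane $\Pi$.

In case (B), $\bar p_i\to x_i$ as well. The rescaled domains $\Omega$ and $\Omega^*_{\bar p_i}$ have the same limit $\Omega_\infty$. It is star-shaped about each $x_i$ with constant density, so it is a cone about each $x_i$. Hence it is a half-space bounded by $\Pi$.

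In case (B), let $f=u$ and $g_i=g_{\bar p_i}$. In case (I), let $f=\nabla u$ and $g_i=\tilde g_{p_i}$. Normalize $u$ so that $g_0(0)=0$, and put $2N=g_0(1)$.

\emph{Case 1: $N$ stays bounded.} In case (B) we have a blow-up sequence centered at $\bar p_0$. The limit of each $g_i$ is convex and has constant increments on the integers, so it is affine. By Lemma \ref{l:mono}, $u_\infty$ is homogeneous about each $x_i$. Subtracting the corresponding identities and using Lemma \ref{l:rigid}(a), we get $\CC(u_\infty)=\emptyset$. This contradicts Lemma \ref{l:compact}.

In case (I), $f$ converges to the gradient of a non-constant entire harmonic function, and this gradient is homogeneous about each $x_i$. So the Hessian annihilates $\Pi$. Being symmetric and trace-free, it vanishes. The gradient is then constant, and it is zero at $x_0$, a contradiction.

\emph{Case 2: $N\to\infty$.} For $x\in\{0,x_0,\dots,x_{n-1}\}$ and $\sigma\ge2$, put
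\[
G_x(\sigma)=\lim\frac1{2N}\log\int_{B_{e^\sigma}(x)}|f|^2.
\]
These limits exist along a subsequence and are convex. Indeed, the expressions are locally bounded by comparison with $g_0$. In case (I) they are convex. In case (B), Lemma \ref{l:star}(a) shows that they become convex on any fixed interval after the center is moved by $o(1)$, and such a move does not affect the limit.

We have $G_{x_0}(\sigma)=\sigma$ at the integers, hence everywhere. By inclusion of balls, $G_x(\sigma)-\sigma\to0$ as $\sigma\to\infty$. Each $G_{x_i}$ has constant increments on the integers, so $G_{x_i}(\sigma)=\sigma$. At the barycenter, convexity gives $G_0(\sigma)\ge\sigma$.

Let $\phi(y)$ be the upper limit of $N^{-1}\log|f(\tilde y)|$ as $T\to\infty$ and $\tilde y\to y$. Let $y_\Pi$ be the projection of $y$ onto $\Pi$, and choose $b>0$ such that $\max_ix_i\cdot y\ge b|y_\Pi|$ for all $y$. Since $|f|$ is subharmonic, for large $|y|$ we have
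\begin{equation}\label{e:phi}
\phi(y)\le\min_i\log|y-x_i|\le\tfrac12\log\big(|y|^2-2b|y_\Pi|+4\big).
\end{equation}
Also, for each large $R$ there is $y_R\in\partial B_R$ with $\phi(y_R)\ge\log R$. By \eqref{e:phi}, $|(y_R)_\Pi|\le2/b$.

Let $\mathbf n$ be the unit normal to $\Pi$ on the side of $y_R$. In case (B) it points into $\Omega_\infty$. Write $t=|y|/R$, and let $\vartheta$ be the angle between $y$ and $\mathbf n$. The region $O=\{1/2<t<2,\ \vartheta<\pi/4\}$ contains $y_R$, and $f$ is harmonic near $\overline O$ for large $T$. On $\overline O$, consider
\[
\psi(y)=\Big(1+\frac bR\Big)\log|y+b\mathbf n|-\frac bR\log R=\log(Rt)+\frac bR\Big(\log t+\frac{\cos\vartheta}t\Big)+O(R^{-2}).
\]
Then $(\phi-\psi)(y_R)\ge-b/R-O(R^{-2})$, whereas \eqref{e:phi} gives
\[
\phi-\psi\le-\frac bR\Big(\log t+\frac{\cos\vartheta+\sin\vartheta}t\Big)+O(R^{-2}).
\]
On $\partial O$ the expression in parentheses is at least $\min\{2-\log2,\ \frac12+\log2,\ 1+\frac12\log2\}>1.1$.

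Fix $R$ large. There is then $\zeta\in C_c^\infty(O)$, equal to $1$ near $y_R$, such that
\[
\max_{\operatorname{supp}\nabla\zeta}(\phi-\psi)<(\phi-\psi)(y_R).
\]
Apply \eqref{e:carleman} to $\zeta f$, with pole at $-b\mathbf n$ and $\tau=(1+b/R)N+O(1)$. Use the mean value inequality near $y_R$ on the left, and interior gradient estimates on the right. Taking logarithms, dividing by $N$ and passing to the upper limit gives $(\phi-\psi)(y_R)\le\max_{\operatorname{supp}\nabla\zeta}(\phi-\psi)$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{t:general}(a)}
We use the counting argument of \cite{CNV}. Fix an integer $l\ge1$, put $\rho=e^{-l}$, and take $T$ from Lemma \ref{l:flat}. Divide $Y$ into at most $2^J$ classes, according to which of the integers $0,-l,\dots,-(J-1)l$ are $T$-good. By \eqref{e:bad}, each non-empty class has only $o(J)$ bad entries.

Cover a class successively by balls of radii $1,\rho,\dots,\rho^J$. Each ball is replaced by at most $C(n)\rho^{-k}$ balls at a good step, and by at most $C(n)\rho^{-n}$ balls at a bad step. So $Y$ is covered by $(2C(n))^J\rho^{-kJ-o(J)}$ balls of radius $\rho^J$. Therefore
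\[
\overline{\dim}_{\mathcal M}Y\le k+\frac{\log(2C(n))}l.
\]
Letting $l\to\infty$ completes the proof. \qed

\section{Examples}\label{s:ex}

\subsection{Proof of Theorem \ref{t:sharp}}
It suffices to treat $n=3$, since we may then take products with $\RR^{n-3}$, and with $[0,1]^{n-3}$ for $K$. We place small bumps beside a curve on which $u$ changes sign. Each generation of bumps bends the curve by an angle comparable to $\omega$.

Write points as $X=(x,z)\in\RR^2\times\RR$. We choose $M$ large, then $\rho$ small, then $\epsilon$ small. The constants $C,c$ are absolute unless otherwise indicated. Put $r_j=\rho^{j+1}$ and $a_j=\epsilon\,\omega(r_j)$.

We construct functions $0=\varphi_0\le\varphi_1\le\cdots$ and smooth Jordan curves $\Gamma_j\subset\{z=0\}$. Let $\Gamma_0$ be the unit circle, and let
\[
u_0=z(|x|^2-1)-\tfrac23z^3.
\]
Let $u_j$ be harmonic in $\Omega_j=B_{10}\cap\{z>\varphi_j(x)\}$, zero on the graph, and equal to $u_0$ on the spherical part of the boundary. We will have $\varphi_j=0$ within distance $2r_j$ of $\Gamma_j$. By odd reflection, $G_j=u_j/z$ is then smooth near $\Gamma_j$ and even in $z$. We require that $G_j=0$ and $\mu_j:=|\nabla G_j|>0$ on $\Gamma_j$, and that for $p,p'\in\Gamma_j$,
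\begin{equation}\label{e:ind}
|\nabla^2G_j|\le\frac{b_j\mu_j(p)}{r_j}\ \text{ on }B_{r_j}(p),\qquad\mu_j(p)\le2\Big(1+\frac{|p-p'|}{r_j}\Big)^{1/2}\mu_j(p'),
\end{equation}
where $b_j\le1/100$. This holds for $j=0$ with $b_0=\rho$. The first inequality implies that $\Gamma_j$ has curvature at most $b_j/r_j$, and that it meets $B_{r_j/2}(p)$ in a single, nearly straight arc.

\emph{The inductive step.} Write $r=r_{j+1}$ and $a=a_{j+1}$, and let $\nu=\nabla G_j/\mu_j$ on $\Gamma_j$. Choose equally spaced points $p_i\in\Gamma_j$, with spacing between $Mr$ and $2Mr$. Fix $\chi\in C_c^\infty(B_1^2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}^2$, and set
\[
\varphi_{j+1}(x)=\varphi_j(x)+ar\sum_i\chi\Big(\frac{x-p_i-5r\nu(p_i)}r\Big).
\]
The new bumps lie at distance between $3r$ and $6r$ from $\Gamma_j$. They are disjoint from each other and from the earlier bumps.

On the $i$-th bump, $G_j$ is positive and comparable to $\mu_j(p_i)r$. Thus in $\Omega_{j+1}$ we have $w:=u_j-u_{j+1}=\sum w_i$, where $w_i\ge0$ is harmonic and has boundary values supported on the $i$-th bump. These values are at most $Ca\mu_j(p_i)r^2$, and they are at least $ca\mu_j(p_i)r^2$ on the flat top of the bump. By the maximum principle,
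\begin{equation}\label{e:poisson}
w_i(X)\le Ca\mu_j(p_i)\,r^4\frac{z+r}{|X-p_i+re_3|^3}.
\end{equation}

The points $p_i$ form an $r$-separated subset of the plane. So \eqref{e:ind} and \eqref{e:poisson} give $w\le Ca\mu_j(p)r^2$ on the upper half of $B_{3r}(p)$, for every $p\in\Gamma_j$. If $p$ is midway between consecutive points $p_i$, this bound improves by the factor $CM^{-1/2}$. The boundary is flat in $B_{3r}(p)$, so by reflection $W=w/z$ satisfies
\[
|\nabla^lW|\le Ca\mu_j(p)r^{1-l}\quad\text{on }B_{2r}(p),\qquad l=0,1,2,
\]
with the same improvement at the midpoints. Harnack's inequality and Hopf's lemma give $W(p_i)\ge ca\mu_j(p_i)r$.

We have $G_{j+1}=G_j-W$. By the implicit function theorem, $G_{j+1}$ vanishes on a smooth Jordan curve $\Gamma_{j+1}=\{p+f(p)\nu(p):p\in\Gamma_j\}$, where
\[
0\le f\le Car,\qquad|f'|\le Ca,\qquad f(p_i)\ge car,
\]
and $f\le CM^{-1/2}ar$ at the midpoints. We fix $M$ so that this last bound is at most $car/2$. Moreover,
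\[
\mu_{j+1}(p+f\nu)=(1+O(a))\,\mu_j(p).
\]

The first inequality in \eqref{e:ind} now holds at step $j+1$ with $b_{j+1}=2\rho b_j+Ca_{j+1}$. For the second, consider the images $\tilde p,\tilde p'\in\Gamma_{j+1}$ of $p,p'\in\Gamma_j$. If $|p-p'|\le10r$, then $\mu_j(p)/\mu_j(p')\le1+\rho$. If $|p-p'|>10r$, then $1+|\tilde p-\tilde p'|/r\ge4(1+|p-p'|/r_j)$. In both cases there is room for the factor $1+O(a)$. This closes the induction.

\emph{Length.} Let $\ell_j$ be the length of $\Gamma_j$. The function $f$ changes by at least $car/2$ between each $p_i$ and the next midpoint, so $\int_{\Gamma_j}|f'|^2\ge cM^{-2}a^2\ell_j$. The curvature of $\Gamma_j$ times $f$ is at most $C\rho b_ja$ in absolute value. The formula for the length of a normal graph therefore gives
\[
\ell_{j+1}\ge\ell_j\big(1+cM^{-2}a_{j+1}^2-C\rho\,b_ja_{j+1}\big).
\]
The recursion for $b_j$ implies that $\sum_{i\le j}b_i^2\le C+C\sum_{i\le j}a_i^2$. So, if $\rho$ is small compared with $M^{-2}$,
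\begin{equation}\label{e:length}
\log\ell_j\ge cM^{-2}\sum_{i\le j}a_i^2-C\ge c'\int_{r_j}^1\omega^2\frac{dt}t-C',
\end{equation}
where $c',C'>0$ depend on $M,\rho,\epsilon$.

\emph{The limit.} Let $\varphi=\lim\varphi_j$, let $\Omega=B_{10}\cap\{z>\varphi\}$, and let $V$ be the graph over $\{|x|<5\}$. The bumps have disjoint supports, so $\operatorname{Lip}\varphi\le C\epsilon$. The gradient of a bump of size $r$ has modulus of continuity at most $C\epsilon\,\omega(r)\min\{1,t/r\}\le C\epsilon\,\omega(t)$. Hence $\varphi\in C^{1,\omega}$ when $\omega(0^+)=0$. The curves $\Gamma_j$ converge to a continuum $K\subset V$, at Hausdorff distance at most $C\epsilon r_{j+1}$ from $\Gamma_j$.

Extend each $u_j$ by zero below its graph. Summing \eqref{e:poisson} and comparing the sum with a Poisson integral, we get
\[
|u_j-u_{j+1}|(X)\le C\epsilon\,\mu_j(p)\,r_{j+1}^2\big(1+|X-p|/r_{j+1}\big)^{1/2}
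\]
for all $p\in\Gamma_j$ and $X\in B_{10}$. Every $p\in K$ is a limit of successive images $p^j\in\Gamma_j$, and $\mu_j(p^j)$ changes by a factor of at most $2$ at each step. It follows that $u_j$ converges uniformly to a function $u$ which is harmonic in $\Omega$ and zero on $V$, and that
\[
|u-u_j|\le C\epsilon\,\mu_j(p^j)r_j^2\qquad\text{on }B_{r_j}(p^j).
\]
By \eqref{e:ind}, the values of $u$ at the two points $p^j+\frac12r_j(e_3\pm\nu)$ therefore have opposite signs, and have size at least $c2^{-j}r_j^2$. So $p\in\Sg(u)$, and by (F1) $u$ vanishes to finite order at $p$. Near the other points of $V$ the boundary is smooth, and Theorem \ref{t:general}(c) applies.

Finally, $\Vol(B_{r_j}(K))\ge\Vol(B_{r_j/2}(\Gamma_j))\ge c\,\ell_jr_j^2$. With \eqref{e:length}, this proves the volume bound. A non-degenerate continuum in $\RR^3$ satisfies $\Vol(B_r(K))\le C\HH^1(K)r^2$ for small $r$. So $\HH^1(K)=\infty$ when the integral diverges. \qed

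\begin{rmk}\label{r:classical}
No Minkowski estimate holds for the set of all boundary points where $u$ has differential zero, even on a convex $C^1$ domain. Let $\psi$ be bounded, continuous, odd and increasing, with $\psi(t)=1/\log(1/t)$ for small $t>0$. Let $\{t_i\}$ be dense in $\RR$, and let $\Omega\subset\RR^2$ lie above the graph of a function with derivative $\sum2^{-i}\psi(t-t_i)$.

At the boundary point $x$ over $t_i$, and for small $r$, the arc $\Omega\cap\partial B_r(x)$ has opening $\vartheta(r)\le\pi-c_i/\log(1/r)$. By \eqref{e:green} and Wirtinger's inequality, every solution satisfies $D'/D\ge2\pi/(r\vartheta(r))$. Hence $D(r)=o(r^2)$, and Poincar\'e's inequality and (F1) give $u(y)=o(|y-x|)$. This happens on a dense subset of the boundary, even when $u>0$. It is the reason why the boundary critical set, both in \cite{M} and here, must be understood in a generalized sense.
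\end{rmk}

\end{document}
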